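\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\sh}{\mathbin{\#}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Propagation with three quarters of a derivative]{Propagation for Schr\"odinger operators with potentials having three quarters of a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

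\begin{document}

\begin{abstract}
We determine how rough a potential $V$ may be, with no assumption on the geometry of its singularities, before classical propagation fails for $-h^2\Delta+V$ on $\RR^n$. If $V$ is a sum of bounded potentials in $H^s$, $s>3/4$, and in $W^{1,1}$, then on average over any orthonormal family of $h^{-n}$ states, Liouville's equation holds as $h\to0$ and no flux is reflected, although the force need not be a function. For $n\geq2$ the exponent is sharp: there is a potential, H\"older continuous of every order below $3/4$, which deflects a positive proportion of the states instantaneously.
\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a bounded, real valued function on $\RR^n$, and put
$$
P:=-h^2\Delta+V,\qquad U(t):=e^{-itP/h},\qquad p:=|\xi|^2+V.
$$
We ask how much regularity $V$ needs in order that $U(t)$ move mass along the Hamilton vector field $H_p$ in the limit $h\to0$.

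When $V\in C^1$, each defect measure $\mu$ of a bounded family with $Pu=o(h)_{L^2}$ obeys $\mu(H_pa)=0$ for all test symbols $a$ \cite{LP,BDL,GW}. A jump of $V$, by contrast, reflects part of an incident wave \cite{Mi}. Between these cases, Galkowski and Wunsch \cite{GW} treated $W^{1,1}$ potentials which are conormal to a hypersurface. They showed that transverse bicharacteristics exist, although the Peano theorem does not apply, and that nothing is reflected along them. Here we remove the hypersurface, and with it all structural assumptions. We find that the threshold on the scales $H^s$ and $C^s$ is $s=3/4$.

Without structure, some restriction on the states is unavoidable. The construction of Castro and Zuazua \cite{CZ} gives a negative potential on the line, H\"older of every order below one, with quasimodes that concentrate at a point. We therefore average over many states, as Lions and Paul \cite{LP} do for $V\in H^1$. Let $\op$ denote Weyl quantization, let $\|A\|_\infty$ be the operator norm, and set
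$$
\|A\|_q:=\big((2\pi h)^n\tr|A|^q\big)^{1/q},\qquad (A,B):=(2\pi h)^n\tr(AB).
$$

\begin{definition}
We write $V\in\VV^s$ if $V=V^\sharp+V^\flat$ with real valued
$$
V^\sharp\in H^s(\RR^n)\cap L^\infty,\qquad V^\flat\in W^{1,1}(\RR^n)\cap L^\infty .
$$
A family of operators $\gamma=\gamma_h$ is \emph{admissible} if $\|\gamma\|_\infty+\|\gamma\|_2$ is bounded as $h\to0$.
\end{definition}

The class $\VV^s$ contains the compactly supported potentials in $C^\alpha$, $\alpha>s$, and those in the conormal classes of \cite{GW}. The projection onto any $O(h^{-n})$ orthonormal functions is admissible. Fix an even $\phi\in C_c^\infty(\{|l|<2\};[0,1])$ equal to $1$ for $|l|\leq1$, and put
$$
V_\lambda:=\phi(D/\lambda)V,\qquad p_\lambda:=|\xi|^2+V_\lambda,\qquad \varphi_t^\lambda:=\exp(tH_{p_\lambda}).
$$

Our first result provides continuous bicharacteristics when the force is only a distribution in $H^{s-1}$.

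\begin{theorem}\label{t:flow}
Suppose that $V\in H^s\cap L^\infty$ with $s>3/4$. Let $\mathbb P_\Lambda$ be the law on $C([0,T];T^*\RR^n)$ of $t\mapsto\varphi_t^\Lambda(\mathbf z)$, where $\mathbf z$ is uniformly distributed in a fixed ball. Then $\{\mathbb P_\Lambda\}_{\Lambda\geq1}$ is tight. Each limit point $\mathbb P$ as $\Lambda\to\infty$ is carried by curves with $\dot x=2\xi$, and
$$
\lim_{\lambda\to\infty}\sup_{0\leq t\leq T}\int\Big|\xi(t)-\xi(0)+\int_0^t\nabla V_\lambda(x(r))\,dr\Big|\,d\mathbb P=0 .
$$
\end{theorem}

The quantum evolution satisfies Liouville's equation, with the force understood in the same way.

\begin{theorem}\label{t:liouville}
Suppose that $V\in\VV^s$ with $s>3/4$ and that $\gamma$ is admissible. Let $f_h(t)$ be the Weyl symbol of $U(t)\gamma U(-t)$. Then for all $a\in C_c^\infty(T^*\RR^n)$ and $T>0$,
$$
\lim_{\lambda\to\infty}\limsup_{h\to0}\sup_{|t|\leq T}\Big|\int af_h(t)-\int af_h(0)-\int_0^t\!\!\int(H_{p_\lambda}a)f_h(r)\,dr\Big|=0 .
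$$
\end{theorem}

In particular, the identity $\mu(H_pa)=0$ survives in the following form for almost all eigenfunctions and quasimodes.

\begin{corollary}\label{c:modes}
Suppose that $V\in\VV^s$ with $s>3/4$. Let $u_j=u_j(h)$, $1\leq j\leq J(h)\leq Ch^{-n}$, be orthonormal, with $\max_j\|(P-E_j)u_j\|_{L^2}=o(h)$ for some real $E_j(h)$. Then for all $a\in C_c^\infty(T^*\RR^n)$,
$$
\lim_{\lambda\to\infty}\limsup_{h\to0}\,h^n\sum_j\big|\ang{\op(H_{p_\lambda}a)u_j,u_j}\big|=0 .
$$
\end{corollary}

We next consider reflection. The quantity $\|\op(a)U(t)\op(b)\|_2^2$ measures the phase space volume carried from $\supp b$ to $\supp a$ in time $t$. Suppose that these supports are disjoint and $t$ is small. For smooth $V$ the quantity tends to zero with $h$. For a jump it can be of size $t$, the coefficient being the flux which changes momentum at the interface. Our main theorem says that there is no such flux for $V\in\VV^s$.

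\begin{theorem}\label{t:main}
Suppose that $V\in\VV^s$ with $s>3/4$, and let $a,b\in C_c^\infty(T^*\RR^n)$. Then, as $\tau\to0$,
\begin{equation}\label{e:main}
\limsup_{h\to0}\sup_{|t|\leq\tau}\Big|\big(U(-t)\op(a)U(t),\op(b)\big)-\int ab-t\int p\,\{a,b\}\Big|=o(\tau).
\end{equation}
In particular, if $\supp a\cap\supp b=\emptyset$, then
$$
\limsup_{h\to0}\sup_{|t|\leq\tau}\|\op(a)U(t)\op(b)\|_2^2=o(\tau).
$$
When $V^\flat=0$, both remainders are $O(\tau^{1+c})$ for some $c=c(s)>0$.
\end{theorem}

Jumps lie in $H^s$ for all $s<1/2$, and random potentials $h^{1/2}W(x/h)$ scatter at a finite rate \cite{EY}. Both examples suggest a threshold of $1/2$. Nevertheless, $3/4$ is optimal.

\begin{theorem}\label{t:sharp}
Let $n\geq2$. There are $a,b\in C_c^\infty(T^*\RR^n)$ with disjoint supports, and $c>0$, such that each of the following holds for some compactly supported $V\in\bigcap_{\alpha<3/4}C^\alpha(\RR^n)$ and some $t_k\downarrow0$.
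\begin{enumerate}
\item[(i)] $V$ is smooth away from a hyperplane and, for every $k$,
$$\liminf_{h\to0}\|\op(a)U(t_k)\op(b)\|_2^2\geq ct_k.$$
\item[(ii)] Along a sequence $h=h_k\to0$, we have $\|\op(a)U(t_k)\op(b)\|_2^2\geq c$.
\end{enumerate}
\end{theorem}

Thus Theorem~\ref{t:main} fails for every $s<3/4$. So does Theorem~\ref{t:liouville}, as one sees by applying it to $|a|^2$ and $\gamma=\op(|b|^2)$ in case (ii). We do not decide the case $s=3/4$, we treat only the Euclidean metric, and we make no claim that the bicharacteristics are unique.

The paper is arranged as follows. Section~\ref{s:flow} contains the classical construction behind Theorem~\ref{t:sharp}, and explains the exponent. After the preliminaries in Section~\ref{s:prelim}, Sections~\ref{s:tech} and~\ref{s:est} prove the central estimate, Proposition~\ref{p:boot}. It says that the momentum averages of an operator which evolves slowly gain almost a quarter of a derivative, and so can be paired with $\nabla V$. The proof is a positive commutator argument on the space of operators. Its error terms pair $\nabla V$ with \emph{products} of slowly evolving operators, and are controlled by the estimate being proved. The positive results follow in Section~\ref{s:prop}, and Theorem~\ref{t:sharp} in Section~\ref{s:sharp}.

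To our knowledge, earlier propagation theorems for unstructured potentials require at least one derivative: $V\in C^1$ for single states, or $V\in H^1_{\mathrm{loc}}$ for mixed states \cite{LP}. The limit is identified with a unique flow in \cite{AFFGP,FLP}, where $\nabla V$ has bounded variation away from Coulomb singularities. The hypersurface results of \cite{GW} and of Gannot and Wunsch \cite{GaW} hold for every state, but depend on conormality. Champagnat and Jabin \cite{CJ} exploit oscillation of the force along trajectories to prove uniqueness of the flow; their hypothesis is $\nabla V\in H^{3/4}\cap L^\infty$, a full derivative above ours.

Several of our tools are borrowed. The gain of a quarter of a derivative is due, for bounded forces, to DiPerna and Lions \cite{DL}, and averaging for mixed quantum states is studied by Golse and M\"oller \cite{GM}. Our commutant is adapted from the multiplier proofs of averaging lemmas in \cite{JLT,AL}. The example is modelled on channelling in bent crystals \cite{Ts} and on the accelerator modes of \cite{Ch}.

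\section{On the bicharacteristic flow below the threshold}\label{s:flow}

In this section we construct a smooth potential, small in $C^\alpha$ and supported in a thin strip, which deflects a fixed proportion of the trajectories crossing it. We work in the plane, with position $(x,y)$ and momentum $(\xi,\eta)$. All trajectories have energy $E\in[1,2]$ and enter with $\xi>0$, and we call $v=\eta/\xi$ the \emph{slope}.

The idea is as follows. A corrugation of depth $\kappa^2$ and frequency $\lambda$ traps the directions within an angle $\kappa$ of its grooves, and can steer them with curvature $\lambda\kappa^2$. About $\kappa^{-1}$ corrugations catch all directions, and with suitable signs their sum has size $\kappa^{3/2}$. For unit curvature this is $\lambda^{-3/4}$.

\subsection{The flow in one layer}
Fix an integer $m\geq1$, let $N$ be a large power of $2$, and put
$$
\ep=N^{-1/m},\qquad \kappa=\ep/N,\qquad \lambda=\ep^{-1}\kappa^{-2}.
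$$
The Rudin--Shapiro signs $c_0,\dots,c_{N-1}=\pm1$ satisfy $|\sum c_je^{ij\theta}|\leq\sqrt{2N}$ for all $\theta$ \cite{Ru}. For $\omega\in[0,2\pi]\times[0,1]$, set $v_j=(j+\omega_2)/N$ and define the \emph{layer}
$$
W_\omega=\sum_{j=0}^{N-1}W_j,\qquad W_j=\kappa^2\beta(x)\,c_j\cos\big(\lambda(y-\tfrac12x^2-v_jx)+\omega_1\big).
$$
Here $\beta\in C_c^\infty((-\lambda^{-1},x_0+\lambda^{-1});[0,1])$ equals $1$ on $[0,x_0]$ and $|\beta'|\leq C\lambda$. The constant $x_0\in(0,1/4)$ is fixed in Lemma~\ref{l:trap}. By Bernstein's inequality,
\begin{equation}\label{e:layer}
|W_\omega|+\lambda^{-1}|\nabla W_\omega|\leq C\kappa^2N^{1/2}.
\end{equation}
A \emph{stack} of $J$ layers is a sum $\sum_{i=0}^{J-1}W_{\omega^i}(x-i,y)$.

\begin{lemma}\label{l:nonres}
Fix $C_0$ and let $N$ be large. A trajectory entering a layer with $|v|\leq4$ crosses it. A trajectory entering a stack of at most $C_0/\ep$ layers with $|v|\leq1$ crosses it with $|v|\leq3$ throughout.
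\end{lemma}
\begin{proof}
Consider a time interval on which the trajectory is in one layer and $2\leq|v|\leq5$. Then $\xi$ and $|\eta-(x+v_j)\xi|$ are bounded below, and
$$
\dot W_j=2\big(\eta-(x+v_j)\xi\big)\pa_yW_j+O(\kappa^2|\beta'|),\qquad\dot\eta=-\sum_j\pa_yW_j .
$$
By \eqref{e:layer}, $|\dot\xi|+|\dot\eta|\leq CN^{1/2}/\ep$. Hence
$$
\frac{d}{dt}\Big(\eta+\sum_j\frac{W_j}{2(\eta-(x+v_j)\xi)}\Big)=O\big(N\kappa^2(|\beta'|+N^{1/2}/\ep)\big).
$$
The sum on the left is $O(N\kappa^2)$, so $\eta$ changes by $O(\ep N^{-1/2})$ on the interval. Since $E$ and $\eta$ determine $v$ up to $o(1)$, $|v|$ cannot climb from $2$ to $3$, or from $4$ to $5$, within $C_0/\ep$ layers.
\end{proof}

A \emph{groove} is a parabola $\bar y(x)=y_0+v_jx+x^2/2$ with $c_j\cos(\lambda y_0+\omega_1)=-1$. Let $(\bar\xi,\bar\eta)(x)$ be its tangent vector of length $\sqrt E$ with $\bar\xi>0$, and introduce
$$
q=\lambda(y-\bar y(x)),\qquad u=\kappa^{-1}(\eta-\bar\eta(x)).
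$$

\begin{lemma}\label{l:trap}
There are absolute constants $x_0,r_0>0$ such that, for $N$ large depending on $m$, a trajectory with $|q|,|u|\leq r_0$ at $x=0$ has $|q|,|u|\leq1$ for $0\leq x\leq x_0$.
\end{lemma}
\begin{proof}
Use $\tau=\lambda\kappa x$ as time and put $\theta=\lambda x/N$, so that $\theta=\tau/\ep$ and $x=\ep^{m+2}\tau$. Then $W_\omega=\kappa^2w(q,\theta)$, where $w=\sum_l\pm\cos(q-(l-j)\theta)$ is $2\pi$-periodic in $\theta$ with mean $-\cos q$. The equations $dy/dx=\eta/\xi$ and $d\eta/dx=-\pa_yW_\omega/(2\xi)$ become Hamilton's equations in $(q,u)$ for
$$
\mathcal H=\kappa^{-2}\Big(\bar\xi-\kappa u\bar\eta/\bar\xi-\sqrt{E-(\bar\eta+\kappa u)^2-\kappa^2w}\Big)+\ep\bar\eta'q
=\frac{Eu^2}{2\bar\xi^3}+\frac{w}{2\bar\xi}+O(\ep).
$$
Here we used $\kappa|\pa_q^kw|\leq\kappa N=\ep$. In this proof, remainder bounds hold for bounded $(q,u)$, with all derivatives in $(q,u,x)$, uniformly in $\theta$.

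Let $\tilde w$ be the primitive in $\theta$ of $w+\cos q$ with mean zero. Then $\tilde w=O(\log N)$. The canonical substitution $u\mapsto u-\ep\pa_q\tilde w/(2\bar\xi)$ turns $\mathcal H$, up to a function of time, into
$$
\mathcal P+O(\ep\log N),\qquad \mathcal P:=\frac{Eu^2}{2\bar\xi^3}+\frac{1-\cos q}{2\bar\xi}.
$$

We now average over the single fast phase, as in \cite{Ne}. Suppose that the Hamiltonian is $\mathcal H_0(q,u,x)+\ep^k\mathcal H_1(q,u,x,\theta)$, where $k\geq0$, both functions are $O(1)$, and $\mathcal H_1$ is periodic with mean zero. Change variables by the time-one map of $\ep^{k+1}\int_0^\theta\mathcal H_1$, computed with $x$ and $\theta$ frozen. The new Hamiltonian is $\mathcal H_0+O(\ep^{k+1})$, and we absorb the mean of the remainder into $\mathcal H_0$.

After $m+3$ steps the variables have changed by $o(1)$, and the Hamiltonian is $\mathcal H_0+O(\ep^{m+3})$ with $\mathcal H_0=\mathcal P+o(1)$. Along a trajectory,
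$$
d\mathcal H_0/dx=\pa_x\mathcal H_0+O(\ep)=\pa_x\mathcal P+o(1).
$$
On $|q|,|u|\leq2$ we have $|\pa_x\mathcal P|\leq C$ and $\mathcal P\asymp q^2+u^2$, with absolute constants. Thus $q^2+u^2\leq C(r_0^2+x_0)+o(1)$ as long as the trajectory stays in this square. It remains to take $r_0$ and $x_0$ small.
\end{proof}

\subsection{The flow through many layers}
One layer traps a fraction of order $\ep$ of the trajectories. We obtain a fixed fraction by stacking layers at random.

\begin{proposition}\label{p:screen}
There are $c>0$ and disjoint compact sets $\Sigma_0,\Sigma_1\subset\{\xi>0,\ 1\leq\xi^2+\eta^2\leq2\}$ with the following property. For every $0<\alpha<3/4$ and $d>0$ there is $W\in C^\infty(\RR^2)$, supported in $0\leq x\leq d$, periodic in $y$ with period at most $d$, and with $\|W\|_{C^\alpha}\leq d$, such that:
\begin{enumerate}
\item every trajectory entering with momentum in $\Sigma_0$ has $3/5\leq\dot x\leq3$ throughout;
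\item the incoming data $(y,\xi,\eta)\in\RR\times\Sigma_0$ whose outgoing momentum lies in $\Sigma_1$ have measure at least $c$ per unit length in $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Give $\Gamma=\{\xi>0,\ 1\leq E\leq2,\ |v|\leq4\}$ the measure $dE\,d\eta$, and choose $\omega$ uniformly at random. An incoming momentum $\mathbf p\in\Gamma$ produces a random outgoing momentum $\mathbf p'$, whose law does not depend on $y$ because $\omega_1$ is uniform. Put $\mathcal Tg(\mathbf p)=\mathbb E\,g(\mathbf p')$, with $g$ extended by zero outside $\Gamma$.

Passage through a layer is injective and preserves $dy\,d\eta\,dE$. So both marginals of the joint measure $\pi$ of $(\mathbf p,\mathbf p')$ on $\Gamma\times\Gamma$ are at most $dE\,d\eta$. It follows that $\mathcal T$ is a contraction on $L^2(\Gamma)$, and that for real $g$
\begin{equation}\label{e:dirichlet}
\int|g(\mathbf p)-g(\mathbf p')|^2d\pi\leq2\ang{(1-\mathcal T)g,g}.
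\end{equation}

Let $\Sigma=\Gamma\cap\{1/2\leq v\leq(1+x_0)/2\}$. Let $\pi_0\leq\pi$ be the contribution of the event that $\mathbf p\in\Sigma$ and that the incoming line, continued to $x=0$, has $|q|,|u|\leq r_0/2$ for some groove. For each $\mathbf p\in\Sigma$ this event has probability comparable to $N\kappa=\ep$. By \eqref{e:layer}, the strips where $\beta$ varies alter $(q,u)$ by $o(1)$. Lemma~\ref{l:trap} therefore shows that the outgoing slope is $v_j+x_0+O(\kappa)$, and in particular $\mathbf p'\notin\Sigma$. A given slope is of this form for some $j$ with probability $O(\ep)$. Hence $\pi_0$ has mass at least $c\ep$, and both of its marginals are at most $C\ep\,dE\,d\eta$.

Put $f=1_\Sigma$ and $g=J^{-1}\sum_{j<J}\mathcal T^jf$, so that $(1-\mathcal T)g=J^{-1}(f-\mathcal T^Jf)$. By \eqref{e:dirichlet},
$$
c\,\ep^{1/2}\leq\|f(\mathbf p)-f(\mathbf p')\|_{L^2(\pi_0)}\leq CJ^{-1/2}+C\ep^{1/2}\|f-g\|_{L^2}.
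$$
Take $J=\lfloor C_0/\ep\rfloor$ with $C_0$ large. Then $\|f-\mathcal T^jf\|_{L^2}\geq c$ for some $j<J$, and so
$$
\ang{f-\mathcal T^jf,f}\geq\tfrac12\|f-\mathcal T^jf\|_{L^2}^2\geq c_1,
$$
with $c_1>0$ absolute. By Lemma~\ref{l:nonres}, the left side is the expected measure, per unit length in $y$, of the trajectories which enter a stack of $j$ independent layers in $\Sigma$ and leave it outside $\Sigma$. Fix a stack for which this measure is at least $c_1$. Let $\Sigma_1$ be the closure of $\Gamma\setminus\Sigma$, and let $\Sigma_0$ be a compact subset of the interior of $\Sigma$ omitting measure at most $c_1/2$.

Finally, shrink the stack by the factor $\ep^2$ in both variables, which leaves momenta unchanged, and translate it into $x\geq0$. Its width is now $O(\ep)$. By \eqref{e:layer}, its $C^\alpha$ norm is at most
$$
C\kappa^2N^{1/2}(\lambda\ep^{-2})^\alpha=C\ep^{2-5\alpha}N^{2\alpha-3/2}.
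$$
This tends to zero as $N\to\infty$ if $2/m<3/2-2\alpha$.
\end{proof}

\section{Semiclassical preliminaries}\label{s:prelim}

\subsection{Operators as symbols}
We identify operators with their Weyl symbols and write $\sh$ for composition; see \cite[Chapter 4]{Zw}. Then $\|F\|_2=\|F\|_{L^2}$ and $(F,F')=\int FF'$, while $\|F\|_\infty$ and $\|F\|_1$ remain the operator and trace norms. Translations of phase space preserve all three norms. We write $(k,\zeta)$ for the variables dual to $(x,\xi)$, and \emph{spectrum} means the support of the Fourier transform. For functions $G(x)$ and $\chi(\xi)$,
\begin{equation}\label{e:weyl}
G\sh F=G(x-\tfrac h2D_\xi)F,\qquad \chi\sh F=\chi(\xi+\tfrac h2D_x)F,
\end{equation}
with the opposite signs for composition on the right. Consequently, if $b$ has $x$-spectrum in $\{|k|\leq2/h\}$ and $\tilde\chi(\xi)=1$ within distance $1$ of the $\xi$-support of $b$, then
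\begin{equation}\label{e:insert}
b=\tilde\chi\sh b=b\sh\tilde\chi .
\end{equation}

The Heisenberg evolution is $U(-t)FU(t)=e^{tX}F$, where
$$
X=X_0+\LL_V,\qquad X_0=2\xi\cdot\pa_x,\qquad\LL_GF=\tfrac ih(G\sh F-F\sh G).
$$
It preserves products, adjoints and the three norms. Transposes will be taken with respect to $(\cdot,\cdot)$; both $X_0$ and $\LL_G$ are antisymmetric.

Given a splitting $G=G^\sharp+G^\flat$, we write
$$
\|G\|_{(s)}:=\|G^\sharp\|_{H^s}+\|\nabla G^\flat\|_{L^1}.
$$
Fourier multipliers act on the two summands separately, so $\|V-V_\lambda\|_{(s)}\to0$ for $V\in\VV^s$. For $a\in C_c^\infty(T^*\RR^n)$ we put $a_h=\phi(h^{1/2}D_x)a$. Then $a-a_h=O(h^\infty)$ in the Schwartz space.

\begin{lemma}\label{l:trace}
Let $G\in L^1$ have spectrum in $\{|l|\leq1/h\}$, let $\chi\in C_c^\infty(\RR^n_\xi)$, and let $a\in C_c^\infty(T^*\RR^n)$. Then
$$
\|\chi\sh G\|_1\leq C\|G\|_{L^1},\qquad\|\LL_G\chi\|_1+\|\LL_Ga_h\|_1\leq C\|\nabla G\|_{L^1},
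$$
uniformly in $0<h\leq1/4$ and under translation of $\chi$.
\end{lemma}
\begin{proof}
By \eqref{e:insert}, $\chi\sh G=\chi\sh G\sh\tilde\chi$. This is a product of two operators with $\|\cdot\|_2$ norm at most $C\|G\|_{L^1}^{1/2}$. For the second estimate, insert $\tilde\chi$ on the left, and expand $\chi$ or $a_h$ in the unitary operators $e=e^{i(k\cdot x+\zeta\cdot\xi)}$. Since $\LL_Ge=\frac ih(G-G(\cdot+h\zeta))\sh e$, the first estimate applies.
\end{proof}

The next lemma replaces the classical formula $-\nabla G\cdot\pa_\xi F$ for $\LL_GF$ by an exact expansion in operator products.

\begin{lemma}\label{l:expand}
Let $G$ be bounded with $\nabla G\in L^q$, $q\in\{1,2\}$. Let $F\in L^2$ have $\xi$-spectrum in $\{|\zeta|\leq C_0R\}$. Then
$$
\LL_GF=\widetilde G\sh F-F\sh\widetilde G+\int G_w\sh F(x,\xi+w/R)\,dw .
$$
The functions $\widetilde G$ and $G_w$ have spectrum in that of $G$, and for every $M$
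$$
\|\widetilde G\|_{L^q}+\ang w^M\|G_w\|_{L^q}\leq C_MR\|\nabla G\|_{L^q}.
$$
\end{lemma}
\begin{proof}
Put $G^0=\phi(hRD)G$ and $\widetilde G=\frac ih(G-G^0)$, and define $G_w$ by
$$
\tfrac ih\big(G^0(x)-G^0(x+hR\theta)\big)\phi(\theta/C_0)=\int G_w(x)e^{iw\cdot\theta}dw .
$$
The identity follows from \eqref{e:weyl}, with $\theta=D_\xi/R$. By Bernstein's inequality, each $\theta$-derivative of the left side is $O(R\|\nabla G\|_{L^q})$ in $L^q_x$, which gives the bound on $G_w$. The bound on $\widetilde G$ is the usual mollifier estimate.
\end{proof}

\subsection{Elliptic estimates}
Conservation of energy allows us to discard the frequencies of $V$ above $1/h$. Put $V^h=\phi(8hD)V$, and let $U^h(t)$ be the corresponding propagator.

\begin{lemma}\label{l:trunc}
Let $V\in\VV^s$, $s>1/2$, with $\|V\|_{L^\infty}$ sufficiently small. If $a\in C_c^\infty(\{|\xi|<1/100\})$, then
$$
\lim_{h\to0}\sup_{|t|\leq T}\|U(-t)aU(t)-U^h(-t)aU^h(t)\|_2=0 .
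$$
\end{lemma}
\begin{proof}
We first note that $\|V(\cdot+y)-V\|_{L^2}^2=o(|y|)$. This is clear for $V^\sharp$. For $V^\flat$, the difference is bounded and tends to zero in measure, while the difference quotients are bounded in $L^1$ and equi-integrable. Averaging over $|y|\leq h$ gives
$$
\omega^2:=\int\min(1,h^2|l|^2)|\widehat V(l)|^2dl=o(h).
$$
Moreover $\|[V,\chi]\|_2\leq C\omega$ for each $\chi\in C_c^\infty(\RR^n_\xi)$.

Let $\chi_1$ be supported in $|\xi|<1/50$ and equal to $1$ for $|\xi|\leq1/60$. Let $\chi_2$ be supported in $|\xi|<1/16$ and equal to $1$ for $|\xi|\leq1/20$. Denote by $\Pi$, $\pi_1$, $\pi_2$ the spectral projections onto $P\leq1/900$, $|hD|\leq1/50$, $|hD|\geq1/20$. The operators $Y_1=(1-\Pi)\chi_1$ and $Y_2=(1-\chi_2)\Pi$ satisfy
$$
PY_1-Y_1\pi_1P\pi_1=(1-\Pi)[V,\chi_1]\pi_1,\qquad \pi_2P\pi_2Y_2-Y_2P=-\pi_2[V,\chi_2]\Pi .
$$
On the ranges of the relevant projections, each equation reads $HY-YH'=E$ with $\inf H\geq\sup H'+c$. Thus $Y=\int_0^\infty e^{-rH}Ee^{rH'}dr$ and $\|Y_j\|_2\leq C\omega$. It follows that
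$$
\|(1-\chi_2)U(t)\chi_1\|_2\leq C\omega\quad\text{for all }t,
$$
and the same holds for $U^h$.

Now put $B=U(t)a_h$, $B'=U^h(t)a_h$ and $W=V-V^h$. We have $a_h=\chi_1a_h$ for small $h$, and also $\chi_2W\chi_2=0$, $\|\chi_2W\|_2\leq C\omega$, and $\|W\|_\infty\leq C$. Inserting $\chi_2+(1-\chi_2)$ on both sides of $W$ gives
$$
\Big|\frac d{dt}\|B-B'\|_2^2\Big|\leq\frac2h|(B^*,WB')|\leq C\omega^2/h=o(1).
$$
Applying this to $a$ and $\bar a$ proves the lemma.
\end{proof}

\section{Technical estimates}\label{s:tech}

In this section and the next, $s>3/4$ and $0<h\leq1/4$. The potential $V\in\VV^s$ has both summands with spectrum in $\{|l|\leq1/(4h)\}$, and we put
$$
\delta=\tfrac12(s-\tfrac34),\qquad\ep=\|V\|_{(s)}.
$$
No constant depends on $h$ or on $V$.

\subsection{Slowly evolving operators}
For $\lambda\geq1$ define
$$
[F]=\sup_{r>0}r^{-1/2}\|e^{rX}F-F\|_2,\qquad\NN_\lambda(F)=\|F\|_\infty+\|F\|_2+\lambda^{-1/4}[F].
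$$
A bound on $\NN_\lambda(F)$ means that $F$ changes little in times shorter than $\lambda^{-1/2}$. These norms are invariant under $e^{tX}$ and under adjoints, and
\begin{equation}\label{e:algebra}
\NN_\lambda(f\sh g)\leq\NN_\lambda(f)\|g\|_\infty+\|f\|_\infty\NN_\lambda(g),\qquad\NN_\nu\leq(1+\lambda/\nu)^{1/4}\NN_\lambda .
\end{equation}
We need three further objects.

\emph{Test symbols.} Let $A_1=\{|k|\leq2\}$, and $A_\nu=\{\nu/2\leq|k|\leq2\nu\}$ for $\nu=2,4,\dots$. A test symbol of frequency $\nu$ is a function $b$ with $x$-spectrum in $A_\nu$, with $\xi$-support in some ball of radius one, and with
$$
|b|_*:=\|\ang{D_\xi}^2b\|_{L^2}<\infty.
$$

\emph{Cutoffs.} Fix $\chi_0\in C_c^\infty(\RR^n_\xi;[0,1])$ whose translates by $\mathbb Z^n$ sum to $1$. A cutoff is a map $QF=\chi\sh F\sh\chi'$, where $\chi,\chi'$ are two such translates. Cutoffs commute with $X_0$, and their transposes are cutoffs. Whenever we use \eqref{e:insert}, we take $\tilde\chi$ to be a sum of boundedly many translates of $\chi_0$.

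\emph{Smoothing operators.} Put $Z=\lambda^{1/2}$ and let $1\leq R\leq Z$. For $z=(y,w)\in\RR^{2n}$ and $m\in C_c^\infty(\RR^{2n})$, set
$$
\sigma_zF=F(x+y/\lambda,\xi+w/R),\qquad S(m,z)=\sigma_z\,m(D_x/\lambda,D_\xi/R)=\int\check m(z')\sigma_{z+z'}\,dz'.
$$
The function $m$ always ranges over a bounded subset of $C_c^\infty$, on which constants may depend. These operators are uniformly bounded for $\|\cdot\|_2$ and $\|\cdot\|_\infty$, and the transpose of $S(m,z)$ is $S(m(-\,\cdot),-z)$. We write $S_{\lambda,z}$ for the case $m=\phi\otimes\phi$, $R=Z$, and we use the weight
$$
\rho(z)=1+|y|+|w|^{1/2}.
$$

Our aim is to prove the following two estimates together:
\begin{align}
|(b,F)|&\leq K\nu^{\delta-1/4}|b|_*\,\NN_\nu(F),\tag{A}\label{A}\\
\NN_\lambda(QS_{\lambda,z}Q'F)&\leq L\rho(z)\,\NN_\lambda(F).\tag{B}\label{B}
\end{align}
In \eqref{A}, $b$ is any test symbol of dyadic frequency $\nu\leq1/h$. In \eqref{B}, the cutoffs $Q,Q'$, the scale $\lambda\geq1$ and the point $z$ are arbitrary. By a partition of unity, \eqref{A} extends with a constant factor to $\xi$-supports of any fixed diameter.

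\subsection{Commutator estimates}
In this subsection we assume \eqref{A} and \eqref{B}. We write $C_*$ for constants which may depend on $K$ and $L$.

If $\Lambda$ is a large fixed multiple of $\lambda$, then $S(m,z)=S(m,z)S_{\Lambda,0}$. Hence $S(m,z)=\int\check m(z')S_{\Lambda,z''}\,dz'$, where $\rho(z'')\leq C\rho(z)\ang{z'}(Z/R)^{1/2}$. Since $\NN_\Lambda$ and $\NN_\lambda$ are comparable, \eqref{B} gives
\begin{equation}\label{e:Bgen}
\NN_\lambda(QS(m,z)Q'f)\leq C_*\rho(z)(Z/R)^{1/2}\NN_\lambda(f).
\end{equation}

\begin{lemma}\label{l:block}
Let $G\in L^2$ have spectrum in $A_\nu$, $\nu\leq1/h$, and let $S=S(m,z)$. Then
\begin{multline*}
(1+\lambda/\nu)^{-1/4}\big|(Q\LL_GSQ'f,g)\big|+\big|([\LL_G,Q]SQ'f,g)\big|\\
\leq C_*Z\nu^{3/4+\delta}\|G\|_{L^2}\big(\rho(z)\NN_\lambda(f)\|g\|_\infty+\|f\|_\infty\NN_\lambda(g)\big).
\end{multline*}
\end{lemma}
\begin{proof}
Denote the last factor by $\mathcal M$, and apply Lemma~\ref{l:expand} to $\LL_GSQ'f$. By \eqref{e:insert}, the integrand contributes
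$$
\big(\chi\sh G_w,\ T_wf\sh g\big),\qquad T_wf:=\tilde\chi\sh\big(S(m,z+(0,w))Q'f\big)\sh\chi' .
$$
By \eqref{e:weyl}, $\chi\sh G_w$ has $x$-spectrum in $A_\nu$ and $\xi$-support of bounded diameter, and
$$
|\chi\sh G_w|_*\leq C\|G_w\|_{L^2}\leq C_M\ang w^{-M}R\nu\|G\|_{L^2}.
$$
By \eqref{e:algebra} and \eqref{e:Bgen},
$$
\NN_\nu(T_wf\sh g)\leq C_*\ang w(1+\lambda/\nu)^{1/4}(Z/R)^{1/2}\mathcal M.
$$
We apply \eqref{A}, integrate in $w$, and use $R(Z/R)^{1/2}\leq Z$. The two terms containing $\widetilde G$ are handled in the same way, using cyclicity of the trace when $\widetilde G$ stands on the right. This bounds the first pairing.

For the second, we have
$$
[\LL_G,Q]F=(\LL_G\chi)\sh F\sh\chi'+\chi\sh F\sh(\LL_G\chi'),\qquad|\LL_G\chi|_*\leq C\nu\|G\|_{L^2}.
$$
The same argument applies without the factor $R$. It gives the claim because $(1+\lambda/\nu)^{1/4}(Z/R)^{1/2}\leq CZ$.
\end{proof}

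\begin{lemma}\label{l:comm}
Let $T=QS(m,z)Q'$. Then
$$
\big|([\LL_V,T]f,g)\big|\leq C_*\ep Z\rho(z)\,\NN_\lambda(f)\big(\NN_\lambda(g)+\rho(z)\|g\|_\infty\big).
$$
\end{lemma}
\begin{proof}
Write $S=S(m,z)$. For any $G$,
\begin{equation}\label{e:three}
[\LL_G,T]=[\LL_G,Q]SQ'+Q[\LL_G,S]Q'+QS[\LL_G,Q'] .
\end{equation}
The transpose of the last term has the form of the first. Likewise, the transpose of $QS\LL_GQ'$ has the form $-Q\LL_GSQ'$.

For $G=V^\flat$, Lemmas~\ref{l:trace} and~\ref{l:expand}, with $q=1$, therefore bound the pairing by $C\ep Z\|f\|_\infty\|g\|_\infty$.

Next, decompose $V^\sharp=\sum_{\nu\leq1/h}G^\nu$ into Littlewood--Paley pieces with spectrum in $A_\nu$. Then
\begin{equation}\label{e:sum}
\sum_\nu\nu^{3/4+\delta}\|G^\nu\|_{L^2}\leq C\ep .
\end{equation}
So it suffices to prove the lemma for $G=G^\nu$, with $\nu^{3/4+\delta}\|G\|_{L^2}$ in place of $\ep$. Lemma~\ref{l:block} and its transpose do this for the outer terms of \eqref{e:three}. They also do it for the middle term when $\nu>\lambda$.

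When $\nu\leq\lambda$ we need the cancellation in the middle term. The operator $\LL_G$ preserves $\zeta$ and moves $k/\lambda$ by at most $2$. So $[\LL_G,S]=[\LL_G,S]S(\tilde m,0)$ if $\tilde m=1$ within distance $2$ of $\supp m$. Since $\sigma_z\LL_G=\LL_{G(\cdot+y/\lambda)}\sigma_z$, we obtain
$$
[\LL_G,S]=\int\check m(z')\,\LL_{G_{z'}}S(\tilde m,z+z')\,dz',\qquad G_{z'}=G-G\big(\cdot+(y+y')/\lambda\big).
$$
Here $\|G_{z'}\|_{L^2}\leq C\rho(z)\ang{z'}(\nu/\lambda)\|G\|_{L^2}$. The factor $\nu/\lambda$ absorbs the loss $(1+\lambda/\nu)^{1/4}$ in Lemma~\ref{l:block}, and that lemma gives the required bound.
\end{proof}

\section{Estimates for the Heisenberg equation}\label{s:est}

We now show that \eqref{A} and \eqref{B} improve themselves. Put $\mathcal A_r=r^{-1}\int_0^re^{tX}dt$. If $\NN_\lambda(F)\leq1$, then
\begin{equation}\label{e:avg}
\NN_\lambda(\mathcal A_rF)\leq1,\qquad\|F-\mathcal A_rF\|_2\leq(rZ)^{1/2},\qquad\|X\mathcal A_rF\|_2\leq(Z/r)^{1/2}.
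\end{equation}
We also use the identity
\begin{equation}\label{e:free}
[X_0,\mathbf m(D_x,D_\xi)]=-2(k\cdot\pa_\zeta\mathbf m)(D_x,D_\xi).
\end{equation}
It shows, in particular, that the operators $T$ below preserve the domain of $X$ in $L^2$.

\begin{lemma}\label{l:B}
There is $L_0=L_0(n)$ such that, if \eqref{A} and \eqref{B} hold and $\ep$ is small depending on $K$ and $L$, then \eqref{B} holds with constant $L_0$.
\end{lemma}
\begin{proof}
Let $T=QS_{\lambda,z}Q'$, $\rho=\rho(z)$ and $\NN_\lambda(F)\leq1$. Since $\|TF\|_\infty+\|TF\|_2\leq C$, we need only estimate $[TF]$. Fix $r>0$ and put
$$
f=\mathcal A_rF,\qquad d=e^{rX}Tf-Tf,\qquad g=\frac1r\int_0^re^{-tX}d^*\,dt .
$$
Then $\|g\|_2\leq\|d\|_2\leq C$ and $\|g\|_\infty\leq C$, while $\NN_\lambda(g)\leq2L\rho$ by \eqref{B}. Moreover
$$
r^{-1}\|d\|_2^2=(XTf,g)=(TXf,g)+([X_0,T]f,g)+([\LL_V,T]f,g).
$$
By \eqref{e:free}, the norm of $[X_0,T]$ on $L^2$ is at most $C\ang w\lambda/Z\leq CZ\rho^2$. Using \eqref{e:avg} and Lemma~\ref{l:comm} for the other two terms, we find
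$$
\|d\|_2^2\leq C(rZ)^{1/2}\|d\|_2+(C+C_*\ep)\,rZ\rho^2 .
$$
If $C_*\ep\leq1$, then $\|d\|_2\leq C\rho(rZ)^{1/2}$. Since $\|T(F-f)\|_2\leq C(rZ)^{1/2}$, we conclude that $[TF]\leq C\rho\lambda^{1/4}$.
\end{proof}

\begin{lemma}\label{l:A}
There is $K_0=K_0(n,s)$ such that, if \eqref{A} and \eqref{B} hold and $\ep$ is small depending on $K$ and $L$, then \eqref{A} holds with constant $K_0$.
\end{lemma}
\begin{proof}
At frequency one, \eqref{A} is the Cauchy--Schwarz inequality. Let $b$ be a test symbol of frequency $\lambda\in[2,1/h]$. By \eqref{e:insert} we can choose $QF=\tilde\chi\sh F\sh\tilde\chi$, a sum of boundedly many cutoffs, with $Qb=b$. Take $0\leq\psi\in C_c^\infty(\RR^n\setminus0)$ equal to $1$ for $1/2\leq|k|\leq2$, and define
$$
\mathbf m(k,\zeta)=\psi(k/\lambda)\phi(\zeta/Z)\frac{k\cdot\zeta}{\lambda\ang\zeta},\qquad T=Q\,\mathbf m(D_x,D_\xi)\,Q .
$$
The function $\mathbf m$ is bounded. Since $k\cdot\pa_\zeta(k\cdot\zeta/\ang\zeta)\geq|k|^2\ang\zeta^{-3}$ and $\lambda/Z=Z$,
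\begin{equation}\label{e:positive}
k\cdot\pa_\zeta\mathbf m\geq\tfrac14\lambda\,1_{A_\lambda}(k)\ang\zeta^{-3}-CZ .
\end{equation}
A dyadic decomposition in $\zeta$ writes $\mathbf m(D_x,D_\xi)$ as a sum of $O(\log\lambda)$ operators $S(m,0)$ with $1\leq R\leq Z$. Lemma~\ref{l:comm} applies to each of them.

Let $f$ be a bounded operator in the domain of $X$. By antisymmetry,
$$
|([X,T]f,f^*)|\leq C\|f\|_2\|Xf\|_2 .
$$
We combine this with \eqref{e:free}, \eqref{e:positive} and Lemma~\ref{l:comm}. If $C_*\ep\leq1$, the result is
$$
\lambda\big\|1_{A_\lambda}(D_x)\ang{D_\xi}^{-3/2}Qf\big\|_2^2\leq C\|f\|_2\|Xf\|_2+CZ(\log\lambda)\NN_\lambda(f)^2 .
$$
As $(b,f)=(b,Qf)$, it follows that
\begin{equation}\label{e:virial}
|(b,f)|^2\leq C\lambda^{-1}|b|_*^2\big(\|f\|_2\|Xf\|_2+Z(\log\lambda)\NN_\lambda(f)^2\big).
\end{equation}

Now let $\NN_\lambda(F)\leq1$. Put $r_j=2^{-j}/Z$, let $J$ be the first index with $r_J\leq1/\lambda$, and write
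$$
F=\mathcal A_{r_0}F+\sum_{j=1}^J(\mathcal A_{r_j}-\mathcal A_{r_{j-1}})F+(F-\mathcal A_{r_J}F).
$$
By \eqref{e:avg}, the last term has $L^2$ norm at most $\lambda^{-1/4}$. Each of the other terms $f$ satisfies $\NN_\lambda(f)\leq2$ and $\|f\|_2\|Xf\|_2\leq CZ$. Hence \eqref{e:virial} gives
$$
|(b,F)|\leq C\lambda^{-1/4}(\log\lambda)^{3/2}|b|_*\leq K_0\lambda^{\delta-1/4}|b|_* .\qedhere
$$
\end{proof}

\begin{proposition}\label{p:boot}
There is $\ep_0=\ep_0(n,s)>0$ such that \eqref{A} and \eqref{B} hold with constants $K_0,L_0$ whenever $\ep\leq\ep_0$.
\end{proposition}
\begin{proof}
Choose $\ep_0$ so that Lemmas~\ref{l:B} and~\ref{l:A} apply with $K=2K_0$ and $L=4L_0$. Fix $h$ and consider the potentials $cV$, $0\leq c\leq1$, with generators $X_c$. The proofs of the two lemmas use \eqref{A} and \eqref{B} only to estimate $[\LL_V,T]$. So their conclusions hold for $c=0$.

By Duhamel's formula,
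$$
\|e^{rX_c}F-e^{rX_{c'}}F\|_2\leq2\min\big(1,\ r|c-c'|h^{-1}\|V\|_{L^\infty}\big)\|F\|_2 .
$$
If $|c-c'|\|V\|_{L^\infty}\leq h/4$, the norms $\NN_\lambda$ for $c$ and $c'$ therefore differ by at most a factor of two, for all $\lambda\geq1$. The estimates with constants $K_0,L_0$ at $c'$ then imply those with $2K_0,4L_0$ at $c$, and the lemmas restore $K_0,L_0$. We reach $c=1$ in finitely many steps.
\end{proof}

\section{Propagation for potentials in $\VV^s$}\label{s:prop}

Let $V\in\VV^s$ with $s>3/4$. Replacing $(h,V,t,\xi)$ by $(ch,c^2V,t/c,c\xi)$ leaves the propagator unchanged, and preserves the statements of our theorems. We may therefore assume that the symbols $a,b$ are supported in $|\xi|<1/100$, that Lemma~\ref{l:trunc} applies to $V$, and that Proposition~\ref{p:boot} applies to $V^h$. In this section $X$ and $\NN_1$ refer to the potential $V^h$.

\begin{lemma}\label{l:force}
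Let $a\in C_c^\infty(T^*\RR^n)$, and let both summands of $G\in\VV^s$ have spectrum in $\{|l|\leq1/(4h)\}$. Then, for small $h$,
$$
|(\LL_Ga_h,F)|\leq C\|G\|_{(s)}\NN_1(F),\qquad\NN_1(a_h)\leq C,
$$
where $C$ depends only on $a$, $n$ and $s$.
\end{lemma}
\begin{proof}
Lemma~\ref{l:trace} takes care of $G^\flat$. By \eqref{e:weyl}, the Fourier transform in $x$ of $\LL_{G^\sharp}a_h$ is a constant times
$$
\int\widehat{G^\sharp}(l)\,h^{-1}\big(\widehat a_h(k-l,\xi-\tfrac h2l)-\widehat a_h(k-l,\xi+\tfrac h2l)\big)\,dl .
$$
It is supported where $\xi$ is bounded and $|k|\leq1/(2h)$. Its $H^2_\xi$ norm is at most
$$
C_M\int|l|\,|\widehat{G^\sharp}(l)|\ang{k-l}^{-M}dl.
$$
Hence the Littlewood--Paley pieces $b_\nu$ of $\LL_{G^\sharp}a_h$ satisfy $|b_\nu|_*\leq C\nu^{1-s}\|G^\sharp\|_{H^s}$. We sum \eqref{A} over $\nu$, using $\NN_\nu\leq\NN_1$, to obtain the first estimate.

The quantity $\NN_1(a_h)$ is finite for each $h$. The first estimate, with $G=V^h$, gives
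$$
\|e^{rX}a_h-a_h\|_2^2=-2\operatorname{Re}\int_0^r(Xa_h,e^{-tX}a_h^*)\,dt\leq Cr\,\NN_1(a_h).
$$
Thus $\NN_1(a_h)\leq C+C\NN_1(a_h)^{1/2}$, which proves the second.
\end{proof}

For fixed $\lambda$ we have $(X_0+\LL_{V_\lambda})a_h\to H_{p_\lambda}a$ in $L^2$, and $V^h-V_\lambda=\phi(8hD)(V-V_\lambda)$ for small $h$. Lemma~\ref{l:force} therefore gives
\begin{equation}\label{e:generator}
|(Xa_h-H_{p_\lambda}a,F)|\leq\big(C\|V-V_\lambda\|_{(s)}+o(1)\big)\NN_1(F)\qquad(h\to0),
\end{equation}
uniformly in $F$.

\begin{proof}[Proof of Theorem~\ref{t:liouville}]
By Lemma~\ref{l:trunc}, applied to $a$ and to $H_{p_\lambda}a$, we may replace $U$ by $U^h$. Up to $o(1)$, the expression to be estimated is then
$$
(Xa_h-H_{p_\lambda}a,F),\qquad F=\int_0^te^{-rX}\gamma\,dr .
$$
Since $\|XF\|_2\leq2\|\gamma\|_2$, we have $\NN_1(F)\leq C_T(\|\gamma\|_\infty+\|\gamma\|_2)$. By \eqref{e:generator}, the upper limit as $h\to0$ is at most
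\begin{equation}\label{e:rate1}
C_T\|V-V_\lambda\|_{(s)}\limsup_{h\to0}\big(\|\gamma\|_\infty+\|\gamma\|_2\big),
\end{equation}
which tends to zero as $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:modes}]
Take $\gamma=\sum_j\theta_j\ang{\cdot,u_j}u_j$, where $|\theta_j|=1$ and $\theta_j\ang{\op(H_{p_\lambda}a)u_j,u_j}\geq0$. This family is admissible, with bounds independent of $\lambda$. The quasimode assumption gives $\|U(t)\gamma U(-t)-\gamma\|_1\to0$ uniformly for $|t|\leq1$. Now use \eqref{e:rate1} with $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:trunc} it suffices to study $(e^{tX}a_h,b_h)$, whose derivative is $(Xa_h,e^{-tX}b_h)$. Lemma~\ref{l:force} shows that
$$
\NN_1(e^{-tX}b_h)\leq C,\qquad\|e^{-tX}b_h-b_h\|_2\leq C|t|^{1/2}.
$$
Also $(H_{p_\lambda}a,b)=\int p_\lambda\{a,b\}$. By \eqref{e:generator}, the left side of \eqref{e:main} is thus at most
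$$
C\tau\big(\|V-V_\lambda\|_{(s)}+\tau^{1/2}\|H_{p_\lambda}a\|_{L^2}+\|V-V_\lambda\|_{L^2}\big)
$$
for each $\lambda\geq1$. Since $\|H_{p_\lambda}a\|_{L^2}\leq C\lambda$, the choice $\lambda=\tau^{-1/4}$ gives $o(\tau)$. If $V^\flat=0$, we run the argument with some $s'\in(3/4,s)$. Then $\|V-V_\lambda\|_{H^{s'}}\leq C\lambda^{s'-s}$, and we obtain $O(\tau^{1+c})$.

The statement for disjoint supports follows from \eqref{e:main}, because
$$
\|\op(a)U(t)\op(b)\|_2^2=\big(U(-t)\op(|a|^2)U(t),\op(|b|^2)\big)+O(h).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flow}]
The potentials $V_\Lambda$ are bounded in $H^s\cap L^\infty$, so the constants above are uniform in $\Lambda$. By conservation of energy, the curves in question stay in a fixed compact set. Let $a\in C_c^\infty$ be real and equal to one of the coordinates near this set.

Each $V_\Lambda$ is smooth with bounded derivatives, so Egorov's theorem identifies the limits as $h\to0$. Taking $b=a$ in Theorem~\ref{t:main} yields
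$$
\int|a\circ\varphi^\Lambda_t-a|^2\leq C|t|^{1+c}.
$$
As the flow preserves volume, Kolmogorov's criterion gives tightness. The equation $\dot x=2\xi$ is preserved under uniform limits.

Next, let $\Lambda\geq2\lambda$, and take $\gamma=\op(f)$ in \eqref{e:rate1}, where $f\in C_c^\infty$ is supported in the initial ball and $|f|\leq1$. Recall that $\|\op(f)\|_\infty\leq1+o(1)$. The supremum over $f$ gives, with $a=\xi_j$ for each $j$,
$$
\int\Big|\xi(t)-\xi(0)+\int_0^t\nabla V_\lambda(x(r))\,dr\Big|\,d\mathbb P_\Lambda\leq C_T\|V_\Lambda-V_\lambda\|_{H^s}.
$$
The integrand is a continuous, nonnegative function of the path. We let $\Lambda\to\infty$ and then $\lambda\to\infty$.
\end{proof}

\section{Failure of propagation for H\"older potentials}\label{s:sharp}

It remains to quantize the construction of Section~\ref{s:flow}. Let $\psi_{\mathbf z}$ be the standard coherent state centred at $\mathbf z$, so that $\|B\|_2^2=\int\|B\psi_{\mathbf z}\|_{L^2}^2d\mathbf z$.

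Suppose that $V$ is bounded, and smooth near the trajectory $\varphi_r(\mathbf z)$, $0\leq r\leq t$. Hagedorn's Gaussian wave packet \cite{Ha} starts at $\psi_{\mathbf z}$, is centred on this trajectory, and solves the Schr\"odinger equation up to $O(h^{3/2})$ in $L^2$. The values of $V$ away from the trajectory contribute only $O(h^\infty)$ to this error. Duhamel's formula and Fatou's lemma give
\begin{equation}\label{e:fatou}
\liminf_{h\to0}\|\op(a)U(t)\op(b)\|_2^2\geq\int|a(\varphi_t(\mathbf z))b(\mathbf z)|^2d\mathbf z,
\end{equation}
where the integral is over the points $\mathbf z$ with such a trajectory.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Call the potential in Proposition~\ref{p:screen} a \emph{screen} with parameters $(\alpha,d)$. We regard it as a function of $(x_1,x_2)$, constant in the remaining variables. All potentials below are multiplied by a fixed function in $C_c^\infty(\RR^n;[0,1])$ which equals $1$ on a large ball. Choose $b$ and $a$ with disjoint supports, equal to $1$ when $x$ is in this ball, $|\xi_j|\leq1$ for $j\geq3$, and $(\xi_1,\xi_2)$ lies in $\Sigma_0$ and $\Sigma_1$ respectively.

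Suppose that $V$ agrees, on $|x_1-x_*|<D\leq1$, with a screen translated to $x_*\in[0,1]$, and that $d\leq D/100$. Consider trajectories which start with $x_*-D/10<x_1<x_*$, with $|x_j|\leq1$ for $j\geq2$, and with momentum as in the definition of $b$. By Proposition~\ref{p:screen}(1), at time $t=D/4$ they have crossed the screen and have not left the slab. By part (2), they contribute at least $cD$ to the integral in \eqref{e:fatou}.

Fix $\alpha_k\uparrow3/4$. For (i), put $D_k=2^{-k-2}$ and $t_k=D_k/4$, and place at $x_1=2^{-k}$ a screen with parameters $(\alpha_k,D_k/100)$. The sum converges in $C^\alpha$ for every $\alpha<3/4$, and is smooth where $x_1\neq0$. The lower bound is \eqref{e:fatou}.

For (ii) we argue inductively, starting from $V^{(0)}=0$ and $h_0=1$. Suppose that $V^{(k-1)}$ consists of finitely many screens, of total width less than $1/2$. If $D_k\leq2^{-k}$ is small enough, at least $c/D_k$ points of $4D_k\mathbb Z\cap[0,1]$ are at distance more than $D_k$ from all of them. At each such point we add a screen with parameters $(\alpha_k,d_k)$, where
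$$
d_k=2^{-k}\min(h_{k-1},D_k/100).
$$
This defines $V^{(k)}$, and adds at most $2^{-k}/100$ to the total width. With $t_k=D_k/4$, the integral in \eqref{e:fatou} for $V^{(k)}$ is bounded below independently of $k$. So we can choose $h_k\leq h_{k-1}/2$ such that $\|\op(a)U(t_k)\op(b)\|_2^2\geq c$ for the potential $V^{(k)}$ and $h=h_k$.

The limit $V=\lim V^{(k)}$ exists in $C^\alpha$ for every $\alpha<3/4$, and $\|V-V^{(k)}\|_{L^\infty}\leq2^{-k}h_k$. For $h=h_k$, the propagators of $V$ and $V^{(k)}$ at time $t_k$ therefore differ by at most $2^{-k}$ in norm. The lower bound persists for $V$ and all large $k$, with a smaller $c$.
\end{proof}

\end{document}
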